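\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pos}{Pos}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}

\begin{document}
\title{Higher Rank Symmetric Spaces and Volume Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N$ be a closed oriented Riemannian manifold, and let $\rho$ be a Zariski dense representation of $\pi_1N$ into the isometry group of a symmetric space $Y$ of noncompact type and of the same dimension. We show that if the marked length spectrum of $\rho$ is at most that of $N$, then the volume of $\rho$ is at most that of $N$, with equality only when $N$ is locally isometric to $Y$ with holonomy $\rho$. Nothing is assumed about the curvature of $N$. The factors of $Y$ may have any rank: we exclude only $SU(p,q)$ and $Sp(p,q)$ with $p>q\ge2$ and nine real exceptional groups. It follows that a closed quotient of $Y$, for example of $SL_m(\R)/SO(m)$, is determined among all Riemannian manifolds by its marked length spectrum and volume, and also by the $C^1$ conjugacy class of its geodesic flow. In the last section we prove that compact domains in $Y$ are strict minimal fillings.
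\end{abstract}

\section{Introduction}

Let $Y=G/K$ be a symmetric space of noncompact type and dimension $n$. Here $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $o$. The irreducible factors may be scaled independently. We call $Y$ \emph{admissible} if each factor either has rank one or belongs to one of the following simple groups:
\begin{equation}\label{list}
\begin{gathered}
\text{any complex simple group},\qquad E_{6(6)},\quad E_{7(7)},\\
SL_m(\R),\quad SL_m(\HH),\quad Sp_{2m}(\R),\quad SO^*(2m),\\
SO(p,q),\quad SU(m,m),\quad Sp(m,m).
\end{gathered}
\end{equation}
By Cartan's classification, the factors left out are those of $SU(p,q)$ and $Sp(p,q)$ with $p>q\ge2$, and of
\[
E_{6(2)},\ E_{6(-14)},\ E_{6(-26)},\ E_{7(-5)},\ E_{7(-25)},\ E_{8(8)},\ E_{8(-24)},\ F_{4(4)},\ G_{2(2)}.
\]

The translation length of an isometry $g$ of $Y$ is $\ell(g)=\inf_y d_Y(y,gy)$. If $N$ is a closed connected Riemannian manifold with universal cover $X$, its marked length spectrum is
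\[
\ell_N(\gamma)=\min_{x\in X}d_X(x,\gamma x),\qquad \gamma\in\pi_1N.
\]
When $N$ is oriented and $n$-dimensional, a representation $\rho:\pi_1N\to G$ has a volume
\[
\vol(\rho)=\int_N P^*\vol_Y,
\]
where $P:X\to Y$ is any locally Lipschitz $\rho$-equivariant map. By Stokes' theorem this does not depend on $P$.

Kim [Ki] in rank one, and Dal'Bo and Kim [DK] in general, showed that a Zariski dense representation is determined by its translation lengths. It is harder to compare a representation with a metric of variable curvature. The basic question, raised in negative curvature by Croke [Cr], is whether longer closed geodesics force larger volume. This is known for negatively curved and Anosov surfaces [CD], [CS], and near a nonpositively curved Anosov metric [GL]. For rank one locally symmetric spaces it follows from the entropy inequality of Besson, Courtois and Gallot [BCG]. That inequality is also the source of the rigidity of their geodesic flows and marked length spectra [BCG], [Ha].

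The entropy inequality has been extended to products of rank one spaces [CF1], [Me]. In irreducible higher rank, the barycenter estimates of Connell and Farb [CF2] have constants that are not sharp, and the conjugacy rigidity of Croke, Eberlein and Kleiner [CEK] assumes nonpositive curvature for both metrics. To our knowledge, no sharp global comparison of lengths and volume was known for any irreducible space of rank at least two.

We prove such a comparison, with its equality case, for all admissible $Y$ (Theorem \ref{main}), and we deduce the rigidity of their geodesic flows. The same construction settles the filling problem for domains in $Y$ (Theorem \ref{fill}). We do not treat the excluded factors, and we do not prove the entropy inequality in higher rank. Nor do we show that the marked length spectrum alone determines the volume of an arbitrary metric, so volume appears as a hypothesis in the rigidity statement of Corollary \ref{closed}.

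The plan of extending boundary functions to $X$ and retracting onto $Y$ is that of [BCG] and of Burago and Ivanov [BI1], [BI2]. The new ingredient is the retraction. From the lengths we build a family of norms on a linear representation, as Rota and Strang [RS] do for the joint spectral radius. We take the moment of inertia of each norm, as in the Binet--Legendre construction [MT], and project it orthogonally to $Y$. The loss in the first step is exactly compensated in the second.

For a linear map $A$ between Euclidean spaces, $\|A\|_1$ denotes the sum of its singular values. This is a norm, and $\|w\otimes\alpha\|_1=|w||\alpha|$. If both spaces have dimension $n$, then
\begin{equation}\label{amgm}
\|A\|_1\le n\quad\Longrightarrow\quad|\det A|\le1,\ \text{with equality only if $A$ is an isometry.}
\end{equation}

\section{Boundary of higher rank symmetric spaces}

In this section $Y$ is irreducible. We replace $G$ by a connected linear group $G\subset SL(V)$ with the same Lie algebra $\mathfrak k\oplus\p$, where $V$ is a real vector space of dimension $s$. Choose an inner product on $V$ for which $K$ is orthogonal and $\p$ consists of symmetric operators. Symmetric operators carry the inner product $\tr(ST)$, and $\Pi$ denotes the orthogonal projection onto $\p$. We scale $Y$ so that the geodesic $e^{tZ}o$ has speed $|Z|=(\tr Z^2)^{1/2}$.

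Let $\mathfrak a\subset\p$ be maximal abelian, and let $\lambda\in\math{a}$ be a restricted weight of $V$ of maximal length. Put $\mu=|\lambda|$ and $Z_0=\lambda/\mu$. Every $Z\in\p$ is $K$-conjugate into $\mathfrak a$, so its operator norm is at most $\mu|Z|$. Hence
\begin{equation}\label{moment}
\tr(ZS)\le\mu|Z|\tr S\qquad\text{for $Z\in\p$ and $S\ge0$.}
\end{equation}
A point $y=go$ of $Y$ defines the norm $\|\xi\|_y=|g^{-1}\xi|$ on $V$. The same bound on operator norms gives
\begin{equation}\label{lip}
\big|\log\|\xi\|_y-\log\|\xi\|_{y'}\big|\le\mu\,d_Y(y,y')\qquad(\xi\ne0).
\end{equation}

Let $E$ be the $\mu$-eigenspace of $Z_0$, which is the weight space of $\lambda$. For a unit vector $\xi\in E$ we have $\langle\Pi(\xi\xi^T),Z_0\rangle=\mu$, while $|\Pi(\xi\xi^T)|\le\mu$ by (\ref{moment}). Therefore
\begin{equation}\label{extreme}
\Pi(\xi\xi^T)=\mu Z_0 .
\end{equation}
Let $Q$ be the parabolic subgroup whose Lie algebra is the sum of the nonnegative eigenspaces of $\operatorname{ad}Z_0$. It preserves $E$. Its unipotent radical acts trivially on $E$, and $Q\cap K$ acts orthogonally. By (\ref{extreme}), an element $Z\in\p$ commuting with $Z_0$ acts on $E$ as the scalar $\mu\langle Z,Z_0\rangle$. So there is a positive character $\chi$ of $Q$ with $|q\xi|=\chi(q)|\xi|$ for all $\xi\in E$.

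Since $G=KQ$, the cone
\[
\mathcal C=K\cdot(E\setminus0)
\]
is $G$-invariant. It lies over the part $G/Q$ of the boundary of $Y$. Let $\nu$ be the distribution of $k\xi$, where $k$ is uniform in $K$ and $\xi$ is uniform in the unit sphere of $E$. We call $V$ \emph{balanced} if $\lambda$ can be chosen so that $Q$ is a maximal parabolic subgroup and
\begin{equation}\label{bal}
\int\xi\xi^T\,d\nu(\xi)=\frac1s\,I .
\end{equation}
The left side is proportional to the average over $K$ of the orthogonal projection onto $E$, and it has trace one. So (\ref{bal}) just says that this average is scalar. The next lemma is the only place where the list (\ref{list}) is used.

\begin{lemma}\label{examples}
Each simple group in {\rm(\ref{list})} has, up to finite covers, a balanced representation.
\end{lemma}

\begin{proof}
In each case below $\lambda$ is a multiple of a fundamental restricted weight, so $Q$ is maximal. We check (\ref{bal}).

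Suppose first that $V$ is a vector space over $\F=\R,\C$ or $\HH$, that $G$ acts $\F$-linearly, and that $K$ acts irreducibly over $\F$. Then $E$ is an $\F$-subspace. The average in question is symmetric, $\F$-linear and commutes with $K$, so it is scalar. This covers:
\begin{itemize}
\item a fundamental representation of a complex simple group;
\item $SL_m(\R)$ on $\R^m$, $SL_m(\HH)$ on $\HH^m$, and $Sp_{2m}(\R)$ on $\R^{2m}$;
\item $SO^*(2m)$ on $\HH^m$, where $K=U(m)$;
\item $E_{6(6)}$ on $\R^{27}$ and $E_{7(7)}$ on $\R^{56}$, which under $K$ are the irreducible modules $\Lambda_0^2\C^8$ of $Sp(4)$ (in its real form) and $\Lambda^2\C^8$ of $SU(8)$.
\end{itemize}

For $SO(m,m)$ with $m\ge3$, and $SU(m,m)$, $Sp(m,m)$ with $m\ge2$, take $V=\F^m\oplus\F^m$. Then $E$ is an isotropic $\F$-line. The measure $\nu$ is the distribution of $(a,b)/\sqrt2$, with $a$ and $b$ independent uniform unit vectors, and (\ref{bal}) follows.

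For $SO(p,q)$ with $p>q$, consider the Clifford algebra on anticommuting generators $e_1,\dots,e_p,f_1,\dots,f_q$ with $e_i^2=1$ and $f_j^2=-1$. Let $Spin(p,q)$ act by left multiplication on its even part $V$, with the monomials as an orthonormal basis. The commuting symmetric involutions $e_if_i$, $1\le i\le q$, span $\mathfrak a$, and all restricted weights have the same length. Take $Z_0$ proportional to $\sum e_if_i$. The projection onto $E$ is
\[
\prod_{i=1}^q\frac{1+e_if_i}2=2^{-q}\sum_{J\subset\{1,\dots,q\}}\ \prod_{i\in J}e_if_i .
\]
If $i\in J$, conjugation by $e_ie_p\in K$ changes the sign of the term indexed by $J$. So only the empty set contributes to the average over $K$.
\end{proof}

\begin{lemma}\label{measure}
If $V$ is balanced, there is $\kappa>0$ such that
\[
\int\psi(g\xi)\,d\nu(\xi)=\int\psi(\xi)\,d\nu(\xi)
\]
for every $g\in G$ and every continuous $\psi$ on $\mathcal C$ that is positively homogeneous of degree $-\kappa$.
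\end{lemma}

\begin{proof}
Let $\delta(q)$ be the absolute value of the determinant of $\operatorname{Ad}q$ on the nilradical of the Lie algebra of $Q$. Because $Q$ is maximal, its positive characters form a one-dimensional group. Both $\delta$ and $\chi$ exceed $1$ at $e^{Z_0}$, so $\delta=\chi^\kappa$ with $\kappa>0$.

Let $\Psi(g)$ be the average of $\psi(g\xi)$ over the unit sphere of $E$. Then $\Psi(gq)=\delta(q)^{-1}\Psi(g)$. For such functions $\int_K\Psi(gk)\,dk$ is independent of $g$; this is the invariant integral of densities on $G/Q$, see [Kn, Chapter VIII].
\end{proof}

\section{Action of isometries on norms}

We keep this notation and assume that $V$ is balanced. The group $G$ acts on norms by $(gF)(\xi)=F(g^{-1}\xi)$. It acts on the cone $\Pos(V)$ of positive definite operators by $\Sigma\mapsto g\Sigma g^T$. The \emph{moment of inertia} of a norm $F$ is
\[
\Sigma(F)=\int F(\xi)^{-\kappa-2}\,\xi\xi^T\,d\nu(\xi).
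\]
It is positive definite, because the support of $\nu$ spans $V$ by (\ref{bal}).

\begin{lemma}\label{inertia}
We have $\Sigma(gF)=g\Sigma(F)g^T$ and $\Sigma(\|\cdot\|_{go})=gg^T/s$. Moreover
\begin{equation}\label{const}
(\kappa+2)\,\mu^2s=2n .
\end{equation}
\end{lemma}

\begin{proof}
The integrand is homogeneous of degree $-\kappa$, so Lemma \ref{measure} gives the first identity. The second follows from the first and (\ref{bal}).

Now differentiate the second identity along $g=e^{tZ}$, with $Z\in\p$, at $t=0$. This gives
\[
(\kappa+2)\int\langle Z\xi,\xi\rangle\,\xi\xi^T\,d\nu=\frac2s\,Z .
\]
Pair with $Z$ and sum over an orthonormal basis of $\p$. The result is
\[
(\kappa+2)\int|\Pi(\xi\xi^T)|^2\,d\nu=\frac{2n}s,
\]
and the integrand equals $\mu^2$ by (\ref{extreme}).
\end{proof}

The map $go\mapsto gg^T$ embeds $Y$ as a totally geodesic submanifold of $\Pos(V)$. Let $\p^\perp$ be the orthogonal complement of $\p$ among the symmetric operators. By Mostow's decomposition [Mo], the map
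\[
\p\times\p^\perp\to\Pos(V),\qquad (Z,B)\mapsto e^Ze^{2B}e^Z,
\]
is a diffeomorphism. Define $\pi(e^Ze^{2B}e^Z)=e^Zo$. This is the nearest point projection to $Y$, and it is $G$-equivariant. Since $I\in\p^\perp$, we have $\pi(c\,gg^T)=go$ for all $c>0$.

The following estimate is the main point. Its proof uses the positive definiteness of $x/\sinh x$, which is familiar from the theory of matrix means [BP].

\begin{lemma}\label{proj}
For $\Sigma\in\Pos(V)$ and $S\ge0$,
\[
|d\pi_\Sigma(S)|\le\frac\mu2\,\tr(\Sigma^{-1}S).
\]
\end{lemma}

\begin{proof}
Both sides are $G$-invariant, so we may assume that $\Sigma=e^{2B}$ with $B\in\p^\perp$. Write
\[
S=\frac d{dt}\Big|_{t=0}e^{tZ}e^{2(B+tB')}e^{tZ},\qquad Z\in\p,\quad B'\in\p^\perp .
\]
Then $|d\pi_\Sigma(S)|=|Z|$. Work in an orthonormal eigenbasis of $B$, with eigenvalues $b_i$, and put $b_{ij}=b_i-b_j$. The operator $S_1=\Sigma^{-1/2}S\Sigma^{-1/2}\ge0$ has entries
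\[
(S_1)_{ij}=2\cosh(b_{ij})\,Z_{ij}+2\,\frac{\sinh b_{ij}}{b_{ij}}\,B'_{ij},
\]
where quotients are extended by continuity to $b_{ij}=0$. Define $S_2$ by
\[
(S_2)_{ij}=\frac{b_{ij}}{\sinh b_{ij}}\,(S_1)_{ij}=2\,b_{ij}\coth(b_{ij})\,Z_{ij}+2B'_{ij}.
\]
The diagonal entries are unchanged, so $\tr S_2=\tr S_1$. The formula
\[
\frac{b_{ij}}{\sinh b_{ij}}=\int_0^\infty\frac{e^{b_i}}{e^{2b_i}+t}\cdot\frac{e^{b_j}}{e^{2b_j}+t}\,dt
\]
shows that $S_2=\int_0^\infty R_tS_1R_t\,dt$, with $R_t=\Sigma^{1/2}(\Sigma+t)^{-1}$. Hence $S_2\ge0$.

Finally, $\tr(ZB')=0$ and $x\coth x\ge1$. Together with (\ref{moment}) this gives
\[
2|Z|^2\le\tr(ZS_2)\le\mu|Z|\tr S_2=\mu|Z|\tr(\Sigma^{-1}S).\qedhere
\]
\end{proof}

In the rest of this section $X$ is a connected Riemannian manifold, possibly with boundary.

\begin{lemma}\label{norms}
Let $F_x$, $x\in X$, be norms on $V$ such that $x\mapsto\log F_x(\xi)$ is $\mu$-Lipschitz for every $\xi\ne0$. Then $P(x)=\pi(\Sigma(F_x))$ is locally Lipschitz, and $\|dP\|_1\le n$ almost everywhere.
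\end{lemma}

\begin{proof}
The map $x\mapsto\Sigma_x=\Sigma(F_x)$ is locally Lipschitz and $\pi$ is smooth. By the theorems of Rademacher and Fubini, at almost every $x$ the differential $\alpha_\xi=d_x\log F_x(\xi)$ exists for $\nu$-almost every $\xi$, and $|\alpha_\xi|\le\mu$. At such a point, dominated convergence gives
\[
d_xP=-(\kappa+2)\int F_x(\xi)^{-\kappa-2}\;d\pi_{\Sigma_x}(\xi\xi^T)\otimes\alpha_\xi\;d\nu(\xi).
\]
By Lemma \ref{proj} and (\ref{const}),
\begin{align*}
\|d_xP\|_1&\le\frac{(\kappa+2)\mu^2}2\int F_x(\xi)^{-\kappa-2}\,\tr(\Sigma_x^{-1}\xi\xi^T)\,d\nu\\
&=\frac{(\kappa+2)\mu^2}2\,\tr(\Sigma_x^{-1}\Sigma_x)=\frac{(\kappa+2)\mu^2s}2=n.\qedhere
\end{align*}
\end{proof}

To allow factors of rank one we need the same bound for them. There we use an exponential barycenter, a variant of the maps in [BCG], [BI2], [Ru].

Let $Y$ be hyperbolic space over the reals, complex numbers, quaternions or Cayley numbers $\F$, scaled so that its maximal curvature is $-1$. Put $k=\dim_\R\F$ and $h=n+k-2$. For $\xi\in\partial Y$, let $b_\xi$ be the Busemann function vanishing at $o$. If $\nu$ is the $K$-invariant probability measure on $\partial Y$, then $e^{-hb_\xi(y)}d\nu(\xi)$ is the corresponding measure for the point $y$. Write $w=\nabla b_\xi$, and let $L_w$ be the orthogonal projection onto the $\F$-line through $w$. The Hessian of $b_\xi$ is $0$ on $w$, is $2$ on the orthogonal complement of $w$ in this line, and is $1$ on the orthogonal complement of the line. Thus
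\begin{equation}\label{hess}
\nabla(e^{2b_\xi}w)=e^{2b_\xi}(I+L_w).
\end{equation}

For a bounded Borel function $\phi$ on $\partial Y$, the function
\[
y\longmapsto\int e^{2b_\xi(y)-(h+2)\phi(\xi)}\,d\nu(\xi)
\]
is proper and has positive definite Hessian. Denote its minimum point by $\beta(\phi)$. The map $\beta$ is $G$-equivariant when $\phi$ is transformed like the functions $\xi\mapsto b_\xi(y)$. In particular $\beta(b_\bullet(y))=y$, since this point is fixed by the stabilizer of $y$.

\begin{lemma}\label{rankone}
Let $\phi_x$, $x\in X$, be bounded Borel functions on $\partial Y$ such that $x\mapsto\phi_x(\xi)$ is $1$-Lipschitz for every $\xi$. Then $P(x)=\beta(\phi_x)$ is locally Lipschitz, and $\|dP\|_1\le n$ almost everywhere.
\end{lemma}

\begin{proof}
By the implicit function theorem, $\beta(\phi)$ depends smoothly on the weight $e^{-(h+2)\phi}\in L^1(\nu)$. This weight is locally Lipschitz in $x$. It is differentiable at almost every $x$, as in Lemma \ref{norms}.

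Fix such an $x$. Let $\sigma$ be the probability measure proportional to $e^{2b_\xi(P(x))-(h+2)\phi_x(\xi)}d\nu$, and put $L=\int L_w\,d\sigma$ and $H=I+L$. Differentiating the critical point equation and using (\ref{hess}), we get
\[
H\,d_xP=(n+k)\int w\otimes d_x\phi_x(\xi)\,d\sigma .
\]

The function $u\mapsto|H^{-1}u|$ is constant on the unit sphere of each $\F$-line. For $k\le4$ this holds because $H$ commutes with the scalars. For $k=8$, the projections onto Cayley lines are $(I+C_t)/2$, where $t$ is a unit vector in $\R^9$. The operators $C_t$ are symmetric, linear in $t$, and satisfy $C_tC_{t'}+C_{t'}C_t=2\langle t,t'\rangle I$. So $H^{-2}$ has the form $aI+C_{t'}$, and $\langle C_{t'}u,u\rangle=\langle t,t'\rangle$ whenever $u$ is a unit vector with $C_tu=u$.

Consequently $|H^{-1}w|^2=k^{-1}\tr(H^{-2}L_w)$. The eigenvalues $l_i$ of $L$ lie in $[0,1]$ and have sum $k$, and $l/(1+l)^2$ is concave on $[0,1]$. Hence
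\[
\int|H^{-1}w|^2\,d\sigma=\frac1k\sum_{i=1}^n\frac{l_i}{(1+l_i)^2}\le\frac1{(1+k/n)^2},
\]
and so $\|d_xP\|_1\le(n+k)\int|H^{-1}w|\,d\sigma\le n$.
\end{proof}

We now return to the notation of the introduction.

\begin{prop}\label{ext}
Let $Y$ be admissible of dimension $n$. Let a group $\Gamma$ act isometrically on $X$, preserving a nonempty subset $A$. Let $f:A\to Y$ be equivariant for a homomorphism $\rho:\Gamma\to G$, and suppose that for some $C\ge0$,
\[
d_Y(f(a),f(a'))\le d_X(a,a')+C\qquad(a,a'\in A).
\]
Then there is a locally Lipschitz $\rho$-equivariant map $P:X\to Y$ with $\|dP\|_1\le n$ almost everywhere. If $C=0$, then $P$ can be chosen to extend $f$.
\end{prop}

\begin{proof}
The projections of $Y$ onto its factors are $1$-Lipschitz, and $\|\cdot\|_1$ satisfies the triangle inequality. So it suffices to treat each factor separately. Scaling $X$ and $Y$ by the same constant does not change $\|dP\|_1$, so we may use the normalizations above.

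If $Y$ comes from the list (\ref{list}), choose a balanced representation and put
\[
F_x(\xi)=\sup_{a\in A}\ e^{-\mu d_X(x,a)}\,\|\xi\|_{f(a)} .
\]
By (\ref{lip}) and the hypothesis, the supremum is finite, so $F_x$ is a norm. Its logarithm is $\mu$-Lipschitz in $x$. We have $F_{\gamma x}=gF_x$ for every lift $g$ of $\rho(\gamma)$ to the linear group. If $C=0$ and $x\in A$, then (\ref{lip}) gives $F_x=\|\cdot\|_{f(x)}$. By Lemmas \ref{inertia} and \ref{norms}, the map $P(x)=\pi(\Sigma(F_x))$ has the required properties.

If $Y$ has rank one, put
\[
\phi_x(\xi)=\sup_{a\in A}\big(b_\xi(f(a))-d_X(x,a)\big)
\]
and use Lemma \ref{rankone} in the same way.
\end{proof}

\section{Marked length spectrum bounds volume}

We first pass from translation lengths to distances.

\begin{lemma}\label{coarse}
Let $N$ be a closed connected Riemannian manifold with universal cover $X$, and fix $x_0\in X$. Let $\rho:\pi_1N\to G$ be Zariski dense, with $\ell(\rho(\gamma))\le\ell_N(\gamma)$ for all $\gamma$. Then there is $C$ such that
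\[
d_Y(o,\rho(\gamma)o)\le d_X(x_0,\gamma x_0)+C\qquad\text{for all }\gamma\in\pi_1N.
\]
\end{lemma}

\begin{proof}
We use the following result of Abels, Margulis and Soifer [AMS] and Benoist [Be], recorded in [GGKW, Theorem 4.12]. There are a finite set $\Phi\subset\pi_1N$ and a constant $C_0$ such that, for each $\gamma$, some $\varphi\in\Phi$ has the property that the Cartan projection of $\rho(\gamma)$ is within $C_0$ of the Jordan projection of $\rho(\gamma\varphi)$. The norms of these two projections are $d_Y(o,\rho(\gamma)o)$ and $\ell(\rho(\gamma\varphi))$. Thus
\[
d_Y(o,\rho(\gamma)o)\le\ell_N(\gamma\varphi)+C_0\le d_X(x_0,\gamma x_0)+\max_{\varphi\in\Phi}d_X(x_0,\varphi x_0)+C_0.\qedhere
\]
\end{proof}

For the equality cases we use Reshetnyak's theorem in its Riemannian form [KMS]: \emph{a locally Lipschitz map between oriented Riemannian $n$-manifolds whose differential is almost everywhere an orientation preserving isometry is a smooth local isometry.}

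\begin{theorem}\label{main}
Let $Y=G/K$ be an admissible symmetric space of dimension $n$, and let $N$ be a closed connected oriented Riemannian $n$-manifold. Let $\rho:\pi_1N\to G$ be a Zariski dense representation such that
\[
\ell(\rho(\gamma))\le\ell_N(\gamma)\qquad\text{for all }\gamma\in\pi_1N .
\]
Then
\[
|\vol(\rho)|\le\vol(N).
\]
Equality holds if and only if there is a $\rho$-equivariant isometry from the universal cover of $N$ onto $Y$.
\end{theorem}

\begin{proof}
Let $X$ be the universal cover and $A=\pi_1N\cdot x_0$, and define $f(\gamma x_0)=\rho(\gamma)o$. By Lemma \ref{coarse}, Proposition \ref{ext} applies. It gives a locally Lipschitz $\rho$-equivariant map $P:X\to Y$ with $\|dP\|_1\le n$ almost everywhere. By (\ref{amgm}),
\[
|\vol(\rho)|=\Big|\int_N\det dP\ d\vol_N\Big|\le\vol(N).
\]

Suppose that equality holds. After reversing the orientation of $N$ if necessary, $\det dP=1$ almost everywhere. By (\ref{amgm}), $dP$ is then almost everywhere an orientation preserving isometry, so $P$ is a smooth local isometry. Since $X$ is complete, $P$ is a covering map. Since $Y$ is simply connected, $P$ is an isometry. The converse is clear.
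\end{proof}

\begin{cor}\label{closed}
Let $M$ be a closed connected locally symmetric manifold whose universal cover $Y$ is admissible, and let $N$ be a closed connected Riemannian manifold of the same dimension. Let $f:N\to M$ be either a map of nonzero degree between oriented manifolds, or a homotopy equivalence, in which case we put $|\deg f|=1$. If $\ell_M(f_*\gamma)\le\ell_N(\gamma)$ for all $\gamma\in\pi_1N$, then
\[
\vol(N)\ge|\deg f|\,\vol(M),
\]
with equality if and only if $f$ is homotopic to a Riemannian covering.

In particular, every Riemannian metric on $M$ with the marked length spectrum and the volume of the locally symmetric metric is isometric to it.
\end{cor}

\begin{proof}
Regard $\rho=f_*$ as a representation into the full isometry group of $Y$. Its image has finite index in $\pi_1M$. The subgroup $\Gamma'=\rho^{-1}(G)$ is normal of finite index in $\pi_1N$; let $N'$ be the corresponding cover. This cover is orientable. Indeed, in the case of a homotopy equivalence it is homotopy equivalent to a closed quotient of $Y$ by a subgroup of $G$.

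The group $\rho(\Gamma')$ is a cocompact lattice in $G$, so it is Zariski dense by Borel's density theorem. Also
\[
|\vol(\rho|_{\Gamma'})|=[\pi_1N:\Gamma']\,|\deg f|\,\vol(M).
\]
Theorem \ref{main} applied to $N'$ gives the inequality.

In the case of equality we obtain a $\Gamma'$-equivariant isometry $P:X\to Y$. For $\gamma\in\pi_1N$, the isometry $\rho(\gamma)^{-1}P\gamma P^{-1}$ commutes with $\rho(\Gamma')$. It therefore has bounded displacement, and it is trivial because $Y$ has no Euclidean factor. So $P$ is equivariant for all of $\pi_1N$. It descends to a Riemannian covering, which is homotopic to $f$ because $M$ is aspherical. The converse is clear.
\end{proof}

The next corollary carries the conjugacy rigidity theorem of [BCG] to higher rank. For admissible spaces and $C^1$ conjugacies, it removes the curvature assumption in [CEK].

\begin{cor}\label{conj}
Let $M$ be as in Corollary \ref{closed}, of dimension $n\ge3$, and let $N$ be any closed connected Riemannian manifold. If the geodesic flows of $N$ and $M$ are conjugate by a time preserving $C^1$ diffeomorphism of their unit tangent bundles, then $N$ is isometric to $M$.
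\end{cor}

\begin{proof}
The dimensions of $N$ and $M$ agree. Since $n\ge3$, a manifold and its unit tangent bundle have the same fundamental group. So the conjugacy induces an isomorphism $\rho:\pi_1N\to\pi_1M$. It sends a closed geodesic in the class of $\gamma$ to a closed geodesic of the same length in the class of $\rho(\gamma)$.

As $M$ has nonpositive curvature, its closed geodesics are noncontractible and are shortest in their free homotopy classes. It follows that $\ell_N(\gamma)=\ell_M(\rho(\gamma))$ for all $\gamma$, and that $N$ has no contractible closed geodesic. By the Lyusternik--Fet theorem, a nonzero group $\pi_j(N)$ with $j\ge2$ would produce such a geodesic. So $N$ is aspherical, and $\rho$ is induced by a homotopy equivalence.

Finally, closed manifolds with $C^1$ conjugate geodesic flows have the same volume [CK]. The equality case of Corollary \ref{closed} now applies.
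\end{proof}

\section{Fillings and spectral radii}

\subsection{Background}

A compact Riemannian manifold with boundary is a \emph{minimal filling}, in the sense of Gromov [Gr], if its volume cannot be decreased without decreasing the distance between some pair of boundary points. Burago and Ivanov conjectured that every simple manifold is a minimal filling. They proved this near Euclidean and real hyperbolic metrics [BI1], [BI2]. For domains in rank one symmetric spaces it follows from the method of [BCG], and Ruan [Ru] treated nearby metrics. Proposition \ref{ext} gives it for admissible spaces of any rank, with no restriction on the size or shape of the domain.

\subsection{Domains are strict minimal fillings}

\begin{theorem}\label{fill}
Let $\Omega$ be a compact connected domain with smooth boundary in an admissible symmetric space $Y$. Let $N$ be a compact connected oriented Riemannian manifold, and let $f:\partial N\to\partial\Omega$ be an orientation preserving diffeomorphism such that
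\[
d_N(a,a')\ge d_Y(f(a),f(a'))\qquad(a,a'\in\partial N).
\]
Then $\vol(N)\ge\vol(\Omega)$, with equality if and only if $f$ extends to an isometry from $N$ onto $\Omega$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{ext} with $X=N$, $A=\partial N$, $C=0$ and trivial $\Gamma$. We get a Lipschitz extension $P:N\to Y$ of $f$ with $\|dP\|_1\le n$. The volume form of $Y$ is exact. Stokes' theorem and (\ref{amgm}) therefore give
\[
\vol(\Omega)=\int_NP^*\vol_Y\le\vol(N).
\]

In the case of equality, $P$ is an orientation preserving local isometry on the interior of $N$, as in Theorem \ref{main}. The number of preimages of a point $y\notin\partial\Omega$ is then the degree of $P$ at $y$. This degree is $1$ inside $\Omega$ and $0$ outside. The image of the interior of $N$ is open and is contained in $\Omega$, so it misses $\partial\Omega$. Hence $P$ is an isometry between the interiors, and it equals $f$ on the boundary. The converse is clear.
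\end{proof}

\subsection{Volume of a linear representation}

For a simple group, the construction uses less than the Riemannian translation lengths: only the largest eigenvalue in $V$ matters. Let $r(g)$ denote the spectral radius of $g$ on $V$. Then $\log r(g)\le\mu\,\ell(g)$ by (\ref{lip}), so the following statement sharpens Theorem \ref{main} for such groups.

\begin{prop}\label{radius}
Let $G\subset SL(V)$ be balanced, with $Y$ and $\mu$ as in Section 2. Let $N$ be a closed connected oriented Riemannian manifold of dimension $n=\dim Y$. Suppose that $\rho:\pi_1N\to G$ acts completely reducibly on $V$, and that for some $\Lambda>0$,
\[
\log r(\rho(\gamma))\le\Lambda\,\ell_N(\gamma)\qquad\text{for all }\gamma\in\pi_1N .
\]
Then $|\vol(\rho)|\le(\Lambda/\mu)^n\vol(N)$. If equality holds, there is a $\rho$-equivariant homothety from the universal cover of $N$ onto $Y$.
\end{prop}

\begin{proof}
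Scale $N$ so that $\Lambda=\mu$. The linear span of $\rho(\pi_1N)$ is a semisimple algebra, so the trace form is nondegenerate on it. Choose a finite set $\Phi\subset\pi_1N$ whose image is a basis of this algebra. For suitable constants $C_1,C_2$,
\[
\|\rho(\gamma)\|\le C_1\max_{\varphi\in\Phi}|\tr\rho(\gamma\varphi)|
\le C_1s\max_{\varphi\in\Phi}r(\rho(\gamma\varphi))\le C_2\,e^{\mu d_X(x_0,\gamma x_0)} .
\]
Hence
\[
F_x(\xi)=\sup_{\gamma\in\pi_1N}e^{-\mu d_X(x,\gamma x_0)}\,|\rho(\gamma)^{-1}\xi|
\]
is finite. It defines an equivariant family of norms as in Lemma \ref{norms}. The proof of Theorem \ref{main} applies to $P(x)=\pi(\Sigma(F_x))$.
\end{proof}

For example, if $G=SL_m(\R)$ and $V=\R^m$, then $\mu^2=(m-1)/m$ and $n=(m-1)(m+2)/2$. In this case $\kappa=m$, and $P(x)$ is the inertia ellipsoid of the unit ball of $F_x$, scaled to have determinant one.

\end{document}
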